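# Proper holomorphic self-mappings of finite type domains without pseudoconvexity

Claude

*Autonomous unpublished manuscript*

## §0 Introduction

Let $M$ be a smooth ($C^\infty$) real hypersurface in a complex manifold of dimension $n\ge 2$. We call $M$ *of finite type* if its D'Angelo type [DA] is finite at every point. Let $h$ be a smooth CR mapping from $M$ into a hypersurface $M'$ of the same dimension. As in [BHR], $h$ has the *Hopf lemma property* at $p$ if $dh(T_pM)$ is not contained in the complex tangent space of $M'$ at $h(p)$. Alexander [A] proved that every proper holomorphic self-mapping of the ball in $\mathbb C^n$ is an automorphism. Whether this holds for all smoothly bounded domains is a long-standing problem (see [PSS]).

We solve this problem for boundaries of finite type and mappings smooth up to the boundary. The Levi form may have any signature, and neither real analyticity nor symmetry is required.

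**Theorem 1.** *Let $\Omega\subset\mathbb C^n$, $n\ge2$, be a bounded domain with smooth boundary of finite type. Every proper holomorphic mapping $H:\Omega\to\Omega$ which is smooth up to $\partial\Omega$ is an automorphism of $\Omega$ and a diffeomorphism of $\overline\Omega$.*

This is due to Pinchuk [P] for strictly pseudoconvex domains and to Bedford and Bell [BB] for pseudoconvex real analytic ones. Huang and Pan [HP] removed pseudoconvexity in the real analytic case. For merely smooth boundaries, the results of [Be], [CPS], [O], [J] require the domain to be invariant under a circle or torus action.

Theorem 1 rests on a result about compact hypersurfaces, which need not bound a domain.

**Theorem 2.** *Let $M$ be a compact, connected, orientable smooth hypersurface of finite type in a complex manifold of dimension $n\ge2$. For a smooth CR mapping $h:M\to M$ the following are equivalent:*

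1. *$h$ is finite-to-one;*
2. *$h$ has the Hopf lemma property at every point;*
3. *$h$ is a local diffeomorphism.*

To apply Theorem 2 we need the Hopf lemma property without any convexity. Baouendi, Huang and Rothschild [BHR] obtained it for essentially finite boundaries. Their idea is that a failure at $p$ puts $H(p)$ in the holomorphic hull of the target, and that symmetric functions on the fibers of $H$ carry this information back to $p$. We apply their idea to the coordinate functions, and find that no hypothesis on the boundary is needed.

**Theorem 3.** *A proper holomorphic mapping between bounded domains in $\mathbb C^n$ with smooth boundaries, smooth up to the boundary, has the Hopf lemma property at every boundary point.*

**Corollary 1.** *Let $M\subset\mathbb C^n$, $n\ge 2$, be a compact connected smooth hypersurface of finite type. Every smooth CR mapping $h:M\to M$ with $\operatorname{Jac}h\not\equiv0$ is a diffeomorphism.*

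*Remark 0.1.* Smoothness up to the boundary is a hypothesis in Theorem 1, and we do not treat self-mappings of domains of infinite type. Entropy was applied to this problem earlier in [CPS] and [O]. Here it produces a repelling periodic point at which the critical sets of the iterates accumulate. Near that point the boundary is CR equivalent to an algebraic hypersurface, so an argument of Bedford [B] for real analytic boundaries becomes available.

## §1 Preliminaries

Let $h:M\to M'$ be a smooth CR mapping. Choose local coordinates $Z,Z'$ and defining functions $\rho,\rho'$. Locally $h$ has a smooth extension $H$ with $\bar\partial H$ flat along $M$. The Taylor series $F$ of $H-H(p)$ at $p\in M$ is a formal holomorphic mapping. The entries of $H_Z$ are CR functions on $M$, and $h$ is a local diffeomorphism exactly where $\operatorname{Jac}h=\det H_Z$ is nonzero. There is a smooth real function $\lambda$ with
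$$\rho'\circ H=\lambda\rho,\qquad\text{and hence}\qquad \lambda\,\rho_Z=(\rho'_{Z'}\circ h)\,H_Z\ \text{ on } M. \tag{1.1}$$
The Hopf lemma property at $p$ means that $\lambda(p)\ne0$.

We call $F$ *finite* if its components generate an ideal of finite codimension. A finite $F$ has nonzero Jacobian, and composition with $F$ is injective on formal series. An ideal of infinite codimension vanishes on some nonconstant formal curve. If $M$ is of finite type, the Taylor series of $\rho$ vanishes on no such curve.

There are formal *normal coordinates* $Z=(z,w)\in\mathbb C^{n-1}\times\mathbb C$ at $p$ [BER]. In them $\rho$ is a real unit times $\operatorname{Im}w-\varphi(z,\bar z,\operatorname{Re}w)$, where $\varphi(z,0,s)=\varphi(0,\bar z,s)=0$. Write $(\chi,\sigma)$ for $(\bar z,\bar w)$. The equation of $M$ becomes $w=Q(z,\chi,\sigma)$, or equivalently $\sigma=\bar Q(\chi,z,w)$, with
$$Q(z,0,\sigma)=Q(0,\chi,\sigma)=\sigma .$$
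The Taylor series of functions on $M$ form the factorial ring $\mathcal R=\mathbb C[[z,w,\chi]]=\mathbb C[[z,\chi,\sigma]]$.

We shall use the following three known results. In connection with the first, recall that finite type implies essential finiteness.

**Theorem A** [BHR]. *Let $M\subset\mathbb C^n$ be a smooth, connected, orientable, essentially finite hypersurface. Let $h$ be a smooth CR mapping into a smooth hypersurface of $\mathbb C^n$, with $\operatorname{Jac}h\not\equiv0$. Then $h$ has the Hopf lemma property at each point whose fiber is compact.*

**Theorem B** [KY]. *Let $g$ be a germ of a smooth CR diffeomorphism of a smooth hypersurface $M$, with $g(q)=q$ and $\|dg_q\|<1$. Then a neighborhood of $q$ is smoothly CR equivalent to an open piece of a hypersurface in $\mathbb C^n$ with a polynomial defining function.*

**Theorem C** (variational principle and Ruelle's inequality [R]). *If a $C^1$ self-mapping of a compact manifold has positive topological entropy on a compact invariant set, then that set carries an ergodic invariant probability measure with a positive Lyapunov exponent.*

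**Lemma 1.2.** *Suppose that $M$ is of finite type and that $h$ has the Hopf lemma property everywhere. Then each $p\in M$ is isolated in its $H$-fiber. The local degree $\mu(p)$ of $H$ is positive, and equals $1$ exactly when $\operatorname{Jac}h(p)\neq0$. If $U$ is a small neighborhood of $p$ in $M$ and $y\in M'$ is close enough to $h(p)$, then*
$$\sum_{x\in U,\ h(x)=y}\mu(x)=\mu(p).$$
*In particular $h$ is open.*

*Proof.* If $F$ vanished on a nonconstant formal curve, so would $\rho$, by (1.1). Hence $F$ is finite, and $|H(Z)-H(p)|\ge c|Z-p|^N$ near $p$ for some $N$. Thus $H$ has the same local degree as its Taylor polynomial of degree $N$, which is holomorphic. This gives the assertions about $\mu(p)$. Since $\lambda\ne0$, we have $H^{-1}(M')=M$ near $p$, and the formula follows from additivity of the degree. $\square$

Let $L_1,\dots,L_{n-1}$ be a local basis of the CR vector fields on $M$. Consider all determinants formed from $n$ of the row vectors $L_{j_1}\cdots L_{j_k}\rho_Z$, $k\ge0$. Let $\tau(p)$ be the least order of vanishing at $p$ of these functions on $M$. Clearly $\tau$ is upper semicontinuous.

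**Lemma 1.3.**

1. *Suppose that $h$ has the Hopf lemma property at $p$. Then $\tau(p)=\tau'(h(p))$ if $\operatorname{Jac}h(p)\ne0$, and $\tau(p)\ge\tau'(h(p))+1$ otherwise.*
2. *If $M$ is of finite type, then $\tau$ is finite.*
3. *If $\rho$ is a polynomial, the level sets of $\tau$ are semialgebraic in a small ball.*

*Proof.* Divide the second identity in (1.1) by $\lambda$ and apply CR vector fields, which annihilate $H_Z$. Each row for $M$ is then a smooth combination of rows for $M'$, composed with $h$ and multiplied by $H_Z$. So each determinant for $M$ is $\operatorname{Jac}h$ times a smooth combination of determinants for $M'$ composed with $h$. This proves (1), on using $h^{-1}$ as well when $\operatorname{Jac}h(p)\ne0$. The same computation shows that $\tau$ is independent of the basis, of the (possibly formal) coordinates, and of multiplication of $\rho$ by a unit.

For (2), write $\bar Q(\chi,Z)=\sum q_\alpha(Z)\chi^\alpha$, so that $q_0=w$. A formal curve annihilating all the $q_\alpha$ would lie in $M$. Hence the $q_\alpha$ generate an ideal of finite codimension. Some $n$ linear combinations of them form a finite mapping, so some $n$ of them have nonzero Jacobian. Now take $\bar Q-\sigma$ as defining function. In the variables $(Z,\chi)$ the CR vector fields are the $\partial/\partial\chi_j$, and at $\chi=0$ the rows are $\alpha!\,\partial q_\alpha/\partial Z$. Thus some determinant is not flat.

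For (3), choose the $L_j$ and a frame of $TM$ with polynomial coefficients. Each set $\{\tau\ge a\}$ is then defined by polynomial equations. $\square$

## §2 Points at which the Hopf lemma property fails

In this section we prove Theorem 3. Let $H:\Omega\to\Omega'$ be as in that theorem, with $\rho,\rho'$ negative inside. Suppose that $\lambda(p)=0$ at some $p\in M=\partial\Omega$, and translate so that $p=H(p)=0$. The classical Hopf lemma excludes this when $n=1$, so assume $n\ge2$.

The discs in the first lemma are modeled on the sector property of Baouendi and Treves [BT].

**Lemma 2.1.** *Every holomorphic function on $\Omega'$ extends holomorphically to a neighborhood of $0$.*

*Proof.* Arrange that $\rho'(y)=-\operatorname{Re}y_n+O(|y|^2)$, and put $e=(0,\dots,0,1)$. Choose $s_0>0$ so that
$$y+v\in\Omega'\quad\text{whenever}\quad y\in\overline{\Omega'},\ \ |y|\le s_0,\ \ 0<|v|\le s_0,\ \ \operatorname{Re}v_n\ge |v|/2. \tag{2.2}$$
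Let $\mathbf n$ be the inner normal of $\Omega$ at $0$, and set $B(\zeta)=H(\epsilon(1-\zeta)\mathbf n)$ on the closed unit disc $\overline\Delta$. For small $\epsilon$ we have $|B|\le s_0/2$ and $B(\overline\Delta\setminus\{1\})\subset\Omega'$. Since $\lambda(0)=0$, (1.1) gives
$$\operatorname{Re}B_n(\zeta)=O(|1-\zeta|^2).$$

Put $B^t(\zeta)=B(\zeta)-t(1-\zeta)^{3/2}e$. For $\zeta\in\partial\Delta$ near $1$,
$$-\operatorname{Re}(1-\zeta)^{3/2}\ge\tfrac12|1-\zeta|^{3/2}.$$
Use (2.2) near $\zeta=1$ and compactness elsewhere. It follows that $B^t(\partial\Delta\setminus\{1\})\subset\Omega'$ for small $t>0$. Fix such a $t$, so small that also $B^t(\overline\Delta)+s_0e\subset\Omega'$ and $|B^t|<s_0$.

For $0<r<1$ let $D=B^t-B^t(r)$. Write $a=|1-\zeta|$ and $b=1-r$. For $\zeta\in\partial\Delta$ near $1$,
$$\rho'(D(\zeta))\le -t\left(b^{3/2}+\tfrac12a^{3/2}\right)+C(a^2+b^2).$$
This is negative when $a$ and $b$ are below some fixed $a_0$. On the arc $a\ge a_0$, compactness gives $D(\zeta)\in\Omega'$ once $b$ is small. So for $r$ close to $1$,
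$$D(r)=0,\qquad |D|\le s_0,\qquad D(\partial\Delta)\subset\Omega',\qquad D(\overline\Delta)+s_0e\subset\Omega'.$$

By (2.2), the boundaries of the discs $D+se$, $0\le s\le s_0$, stay at a distance at least some $\delta>0$ from $\partial\Omega'$. By the continuity principle these discs lift to the envelope of holomorphy of $\Omega'$, where their boundary distance is at least $\delta$. The path $D(r)+se=se$, $0<s\le s_0$, lies in $\Omega'$, so it lifts to itself. Hence the Taylor series at $se$ of any holomorphic function on $\Omega'$ converges on a ball of radius $\delta$. Taking $s$ small proves the lemma. $\square$

Next comes the step taken from [BHR, Proposition 2.17].

**Lemma 2.3.** *The Taylor series $F$ of $H$ at $0$ is finite.*

*Proof.* Fix $j$. The elementary symmetric functions of the values of $Z_j$ on the fibers of $H$ are holomorphic on $\Omega'$. By Lemma 2.1 they extend across $0$. Thus $P_j(Z_j,H(Z))=0$ near $0$ in $\Omega$, where $P_j(X,y)$ is monic in $X$ with coefficients holomorphic near $y=0$. Passing to Taylor series, the nonzero polynomial $P_j(Z_j,0)$ lies in the ideal generated by $F$. This holds for every $j$. $\square$

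The divisibility argument below follows Ebenfelt and Son [ES]; see also [BR].

**Lemma 2.4.** *If $F$ is finite and $\lambda(0)=0$, then $\rho'\circ H$ takes both signs on each side of $M$.*

*Proof.* Use normal coordinates in the source and the target. Write $F=(f,G)$, and let $J(z,w)\neq0$ be the Jacobian of $F$. Multiplying the second identity in (1.1) by the adjugate of $H_Z$ shows that $\lambda$ divides $J(z,w)$ in $\mathcal R$. Being real, it also divides $\bar J(\chi,\sigma)$.

Take a prime factor of the nonunit $\lambda$. Irreducible series stay prime when variables are adjoined. So this factor is associated both to an irreducible series $j_1(z,w)$ and to an irreducible series $j_2(\chi,\sigma)$. Setting $\chi=\sigma=0$ gives $j_1(z,0)=0$, and setting $z=w=0$ gives $j_2(\chi,0)=0$. Hence $w$ and $\sigma$ are associates in $\mathcal R$.

In $\mathcal R$ we have $G=Q'(f,\bar f,\bar G)$. Setting $\chi=\sigma=0$ gives $G(z,0)=0$, so $f(z,0)$ is a finite mapping. Setting only $\sigma=0$, which forces $w=0$, gives
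$$Q'(f(z,0),\bar f(\chi,0),0)=0.$$
Therefore $Q'(\cdot,\cdot,0)=0$. It follows that $\varphi'(\cdot,\cdot,0)=0$, and that $G$ and $\bar G$ are associates in $\mathcal R$.

Write $G=w^kG_0$ with $G_0(z,0)\not\equiv0$. Then $G_0$ and $\bar G_0$ are associates, and setting $\chi=\sigma=0$ shows that $c=G_0(0)\ne0$. Since $\lambda(0)=0$, the series $G$ has no linear term, so $k\ge2$.

Take a smooth real curve with Taylor series $z=0$, $w=te^{i\theta}$. Along it, up to real units, $\rho$ and $\rho'\circ H$ have the expansions
$$t\sin\theta\qquad\text{and}\qquad t^k\operatorname{Im}(ce^{ik\theta})+O(t^{k+1}).$$
Since $k\ge2$, the function $\operatorname{Im}(ce^{ik\theta})$ takes both signs on every open interval of length $\pi$. $\square$

*Proof of Theorem 3.* Lemmas 2.3 and 2.4 contradict the inequality $\rho'\circ H<0$ on $\Omega$. Hence $\lambda$ has no zero on $M$. $\square$

## §3 Inverse images of the critical set

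In this section we prove that (2) implies (3) in Theorem 2. Assume (2), and put
$$V_k=\{x\in M:\operatorname{Jac}h^k(x)=0\},\qquad V_\infty=\bigcup_{k\geq1}V_k.$$
Suppose that $V_1\ne\emptyset$. Lemmas 3.1–3.3 produce a point which, by Lemma 3.5, cannot exist.

**Lemma 3.1.** *There is a nonempty compact set $E\subset\overline{V_\infty}\setminus V_\infty$ with $h^{-1}(E)=E$, on which $h$ has positive topological entropy.*

*Proof.* By Lemma 1.2 and compactness, $\sum_{h(x)=y}\mu(x)$ is locally constant in $y$. So it equals a constant $d$, and $d\ge2$ because $V_1\neq\emptyset$. In particular $h$ is surjective.

Let $K=\overline{V_\infty}$. Since $h$ is open and $h^{-1}(V_\infty)\subset V_\infty$, we have $h^{-1}(K)\subset K$. The finite, upper semicontinuous function $\tau$ attains its maximum over $K$ on a nonempty compact set $K_0$. By Lemma 1.3(1),
$$h^{-1}(K_0)\subset K_0\setminus V_1.$$
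Thus $E=\bigcap_kh^{-k}(K_0)$ is nonempty and compact, and $h^{-1}(E)=E$. It misses $V_1$, and hence $V_\infty$.

Each point of $E$ has exactly $d$ preimages. As $h$ is locally injective near $E$, these are at mutual distances at least some fixed $\epsilon>0$. For $y\in E$, the $d^k$ points of $h^{-k}(y)$ are therefore $(k,\epsilon)$-separated. The entropy is at least $\log d$. $\square$

By Theorem C, the set $E$ carries an ergodic measure $\nu$ with a positive Lyapunov exponent.

**Lemma 3.2.** *All Lyapunov exponents of $\nu$ are positive.*

*Proof.* Pass to the natural extension, an invertible ergodic transformation $T$ on a space of two-sided orbits $\omega$. Fix a global defining function $\rho$. Using a finite atlas and translations, choose measurably a chart centered at each point of $E$.

Let $F_\omega$ be the Taylor series of $H$ in these charts at the base point of $\omega$. Let $A_\omega$ be its linear part, and $\lambda_\omega$ the value of $\lambda$ there. Each coefficient of $F_\omega$ is bounded in $\omega$, and so are $A_\omega^{-1}$ and $\lambda_\omega^{\pm1}$. We write $A^k_\omega=A_{T^{k-1}\omega}\cdots A_\omega$, and similarly for other cocycles.

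Oseledets' theorem gives an invariant splitting into complex subspaces,
$$\mathbb C^n=S^+_\omega\oplus S^-_\omega,$$
with positive exponents on $S^+$ and nonpositive exponents on $S^-$. Since $dh$ is the restriction of $A$ to $TM$, we know that $S^+\ne0$, and must show that $S^-=0$. Call a measurable quantity *tempered* if it grows subexponentially along almost every orbit, in both directions. The projections of the splitting are tempered.

Let $S$ be either summand, assumed nonzero, and let $S'$ be the other. We first construct formal mappings $\psi_\omega:S_\omega\to S'_\omega$, of order at least two, such that $F_\omega$ carries the graph of $\psi_\omega$ to that of $\psi_{T\omega}$. This is the usual construction of formal invariant manifolds (cf. [Ar]). Suppose that tempered terms of degree less than $l$ have been found. The term of degree $l$ must satisfy
$$\psi^{(l)}_{T\omega}=\mathcal L_\omega\psi^{(l)}_\omega+c_\omega,\qquad \mathcal L_\omega\psi=A_\omega\circ\psi\circ A_\omega^{-1},$$
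where $c$ is already known and tempered.

The exponents of $\mathcal L$ have the form $\kappa'-(\kappa_1+\dots+\kappa_l)$, where $\kappa'$ is an exponent on $S'$ and the $\kappa_i$ are exponents on $S$. They are all negative if $S=S^+$, and all positive if $S=S^-$. In these two cases a tempered solution is given respectively by the convergent series
$$\sum_{j\ge1}\mathcal L^{\,j-1}_{T^{1-j}\omega}\,c_{T^{-j}\omega},\qquad\qquad-\sum_{j\ge0}\big(\mathcal L^{\,j+1}_\omega\big)^{-1}c_{T^j\omega}.$$

Now restrict the Taylor series of $\rho$ to the graph of $\psi_\omega$. The result is not zero, because $M$ is of finite type. Let $P_\omega$ be its homogeneous part of lowest degree, a real polynomial on $S_\omega$. By (1.1) and ergodicity, this degree is almost everywhere a constant $m\ge1$, and
$$P_{T^k\omega}\circ A^k_\omega=\lambda_{T^{k-1}\omega}\cdots\lambda_\omega\,P_\omega .$$
By Poincaré recurrence, for almost every $\omega$ the norms $\|P_{T^k\omega}\|$ are bounded above and away from zero along a sequence $k\to\infty$. Take norms in the last identity along this sequence, and apply Birkhoff's theorem.

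For $S=S^+$ the left side grows exponentially, so $\int\log|\lambda|\,d\nu>0$. For $S=S^-$ it grows at most subexponentially, so $\int\log|\lambda|\,d\nu\le0$. Hence $S^-=0$. $\square$

The next lemma is a simple case of Katok's closing argument [K].

**Lemma 3.3.** *Some iterate of $h$ has a local inverse $g$ with a fixed point $q\in E$ at which $\|dg_q\|<1$.*

*Proof.* Fix a Riemannian metric on $M$. By Lemma 3.2 there is an $N$ such that $\phi=\log\|(dh^N)^{-1}\|$ has negative $\nu$-integral. Apply the theorems of Birkhoff and Poincaré to $T^{-N}$. We obtain a backward orbit $x_0,x_{-1},\dots$ of $h^N$ in $E$ which returns arbitrarily close to $x_0$ infinitely often, and constants $C,c>0$ with
$$\sum_{j=1}^k\phi(x_{-j})\le C-2ck\qquad(k\ge1). \tag{3.4}$$

By compactness there is an $\epsilon>0$ with the following property. For each $x\in E$, the local inverse of $h^N$ taking $h^N(x)$ to $x$ is defined on the ball of radius $\epsilon$ about $h^N(x)$, and its derivative there has norm at most $e^{\phi(x)+c}$.

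Put $r=\epsilon e^{-C}$. By (3.4) and induction, the branch $g_k$ of $h^{-Nk}$ taking $x_0$ to $x_{-k}$ is defined on the ball of radius $r$ about $x_0$, and satisfies $\|dg_k\|\le e^{C-ck}$. For a suitable large $k$, the mapping $g=g_k$ is thus a strict contraction of the closed ball of radius $r/2$ into itself. Its fixed point $q=\lim_j g^j(x_0)$ lies in $E$, since $E$ is closed and $h^{-1}(E)=E$. $\square$

The use of the level sets of $\tau$ in the last lemma is adapted from [B].

**Lemma 3.5.** *Suppose that $M$ is CR equivalent, near a point $q\in\overline{V_\infty}$, to a hypersurface with a polynomial defining function. Then $q\in V_\infty$.*

*Proof.* Let $x\in V_k$ and $\tau(x)=a$. By Lemma 1.3(1) we have $\tau(h^k(x))<a$, and hence $\tau(h^k(x'))<a$ for $x'$ near $x$. If such an $x'$ is not in $V_k$, then $\tau(x')=\tau(h^k(x'))<a$. Thus $V_k\cap\{\tau=a\}$ is open, as well as closed, in $\{\tau=a\}$.

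The function $\tau$ is bounded on $M$ and invariant under CR diffeomorphisms. By Lemma 1.3(3), $q$ has a neighborhood $U$ in which the level sets of $\tau$ have finitely many connected components in all. Each component which meets $V_\infty$ lies in some $V_k$. The $V_k$ increase, so $V_\infty\cap U$ lies in a single closed set $V_k$. Hence $q\in V_k$. $\square$

*Proof of Theorem 2.* Assume (2), and suppose that $V_1\neq\emptyset$. By Theorem B, the point $q$ of Lemma 3.3 satisfies the hypothesis of Lemma 3.5. Hence $q\in V_\infty$, although $q\in E$ and $E$ misses $V_\infty$. This contradiction proves (3).

Condition (3) implies (1) by compactness. Finally, assume (1). Then $\operatorname{Jac}h$ vanishes on no open set, since otherwise the rank theorem would give fibers of positive dimension. Theorem A, applied in coordinate charts, gives (2). $\square$

## §4 Consequences of Theorems 2 and 3, and remarks

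*Proof of Theorem 1.* By Theorem 3, $H$ has the Hopf lemma property on $\partial\Omega$. It maps $\partial\Omega$ onto itself, so it permutes the boundary components, and some iterate preserves each of them. By Theorem 2 the Jacobian of this iterate, and hence that of $H$, has no zero on $\partial\Omega$. Its zero set in $\Omega$ is then a compact analytic hypersurface, so it is empty. Thus $H$ is an unbranched covering of some finite degree $d$, and $H^k_*\pi_1(\Omega)$ has index $d^k$.

We finish with an argument going back to Pinchuk [P]. Let $K\subset\Omega$ be a compact deformation retract of $\overline\Omega$. By Montel's theorem there are $k<l$ for which $H^k$ and $H^l$ are as close as we please on $K$. They are then homotopic as mappings from $K$ into $\overline\Omega$, which is a neighborhood retract with the homotopy type of $\Omega$. The corresponding subgroups of $\pi_1(\Omega)$ are conjugate, so $d^k=d^l$ and $d=1$.

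Thus $H$ is an automorphism of $\Omega$. Since it is a local diffeomorphism of $\overline\Omega$ which is injective on $\Omega$, it is a diffeomorphism of $\overline\Omega$. $\square$

*Proof of Corollary 1.* Let $\Omega$ be the domain bounded by $M$. By the Bochner–Hartogs theorem, $h$ extends to a holomorphic mapping $H$ on $\Omega$, smooth up to $M$. By Theorem A and Lemma 1.2, each point of $M$ is isolated in its $H$-fiber. The fibers in $\Omega$ are therefore compact analytic sets, hence finite, and $H$ is open.

The boundary of the bounded open set $H(\Omega)$ lies in $M$. So $H(\Omega)$ misses the connected, unbounded exterior of $M$, and being open it lies in $\Omega$. Thus $H$ is a proper self-mapping of $\Omega$, and Theorem 1 applies. $\square$

*Remark 4.1.* In Theorem 2 the covering $h$ need not be injective. Let $\Gamma$ be the group of mappings
$$(z,w)\mapsto(z+a,\ w+2i\bar az+i|a|^2+t),\qquad a\in\mathbb Z[i],\ t\in\mathbb Z.$$
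The hypersurface $\{\operatorname{Im}w=|z|^2\}/\Gamma$ in $\mathbb C^2/\Gamma$ is compact and strictly pseudoconvex. The dilation $(z,w)\mapsto(2z,4w)$ induces on it a CR covering of degree $16$.

*Remark 4.2.* Finite type cannot be omitted from Theorem 2. On $\mathbb P^1\times S^1\subset\mathbb P^1\times\mathbb C$, the mapping $(z,w)\mapsto(z^2,w)$ satisfies (1) and (2), but not (3).
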